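\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\I{{\mathbf{I}}}
\newcommand\eps{\varepsilon}
\newcommand\sgn{\operatorname{sign}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Robust Chow theorems in higher degree]{Optimal Robust Chow Theorems for Polynomial Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Chow parameters, polynomial threshold function, inverse Littlewood--Offord problem, Ackermann hierarchy}

\begin{abstract}
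Let $f$ be the sign of a polynomial of degree $d$ on $\{-1,1\}^n$. By theorems of Chow and Bruck, the Fourier coefficients of degree at most $d$ determine $f$ among all functions $g$ with values in $[-1,1]$. Let $\kappa_d(\eps)$ be the infimum of the Euclidean distance between these coefficients of $f$ and of $g$, over all $n,f,g$ with $\E|f-g|\ge\eps$.

In 2018, Diakonikolas and Kane proved that $1/\kappa_d(\eps)$ is finite, with a bound of Ackermann type. They asked for its true order, which they expected to be quasi-polynomial in $1/\eps$.

We answer the question for every $d\ge2$, and show that the expected bound fails in each of these degrees. We prove that
$$1/\kappa_2(\eps)=\exp\big((1/\eps)^{\Theta(\log\log(1/\eps))}\big),$$
that $1/\kappa_3(\eps)$ is a tower of height $\Theta(\log(1/\eps))$, and that for every fixed $d\ge3$ the answer is the $d$-th Ackermann function at $\Theta(\log(1/\eps))$.

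The upper bounds are built on the dual set method, which Nguyen and Vu introduced for the inverse Littlewood--Offord problem. The lower bounds come from a telescoping construction.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Chow's theorem}

Let $x$ be uniformly distributed on $\{-1,1\}^n$. A \emph{polynomial threshold function} (PTF) of degree $d$ is a function $f=\sgn p$, where $p$ is a real polynomial of degree at most $d$. We can always choose $p$ without zeros on the cube.

Every function $h$ on the cube is a multilinear polynomial $\sum_I\widehat h(I)x^I$, where $x^I=\prod_{i\in I}x_i$. We write $h^{\le d}$, $h^{<d}$ and $h^{=d}$ for the parts of this sum in the indicated degrees. The coefficients of $h^{\le d}$ are the \emph{degree-$d$ Chow parameters} of $h$. The following result was found by Chow \cite{Chow} in 1961 for $d=1$, and extended by Bruck \cite{Bruck}.

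\begin{theorem}\label{theorem:Chow}
Let $f$ be a PTF of degree $d$ and let $g:\{-1,1\}^n\to[-1,1]$. If $g^{\le d}=f^{\le d}$, then $g=f$.
\end{theorem}

Indeed, $f-g=f|f-g|$, and so
\begin{equation}\label{eqn:Chow}
\E\,|f-g|\,|p|=\E\,(f-g)p=\E\,(f-g)^{\le d}p .
\end{equation}

The theorem has been used in circuit design, voting theory, learning and complexity theory. We refer to \cite{OS,DK} for this history.

\vskip2mm
{\it Notation.} The degree $d$ is fixed. Hidden constants, and the positive integers denoted by $C$, depend only on $d$; in particular they never depend on $n$. Logarithms are to base $2$. We write $\|\cdot\|$ both for the Euclidean norm of a vector and for the norm $(\E h^2)^{1/2}$ of a function. The $m$-th iterate of a function $\Phi$ is $\Phi^{(m)}$.

\subsection{The robust problem}

In applications the Chow parameters are known only approximately, and one needs a stable form of Theorem \ref{theorem:Chow}. Define
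$$\kappa_d(\eps):=\inf\|(f-g)^{\le d}\|,$$
where the infimum is over all $n$, all PTFs $f$ of degree $d$, and all $g:\{-1,1\}^n\to[-1,1]$ with $\E|f-g|\ge\eps$. This is the precision at which the parameters determine $f$ up to error $\eps$.

For $d=1$, estimates depending on $n$ were given by Goldberg \cite{Gold} and Servedio \cite{Ser}. O'Donnell and Servedio \cite{OS} showed that $\kappa_1(\eps)>0$. De, Diakonikolas, Feldman and Servedio then proved that the dependence on $\eps$ is quasi-polynomial.

\begin{theorem}\cite{DDFS}
As $\eps\to0$,
$$(1/\eps)^{\Omega(\log\log(1/\eps))}\le1/\kappa_1(\eps)\le(1/\eps)^{O(\log^2(1/\eps))}.$$
\end{theorem}

They asked for an analogue in higher degree, which is our subject. Diakonikolas and Kane obtained one through an effective form of Hilbert's basis theorem.

\begin{theorem}\label{theorem:DK}\cite{DK}
For all $d$ and $\eps>0$ we have $\kappa_d(\eps)>0$. More precisely, $1/\kappa_d(\eps)$ is bounded by a function growing like $\mathrm{Ackermann}(d+O(1),1/\eps)$.
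\end{theorem}

In the other direction, they noted that $1/\kappa_d(\eps)\ge(1/\eps)^{\Omega(\log^{d-1}(1/\eps))}$. As far as we know, neither bound has been improved for any $d\ge2$. In \cite[Section 5]{DK} they posed the problem of finding the true order of $\kappa_d$. In \cite[Section 1.2]{DK} they stated their belief that it is quasi-polynomial for each fixed $d$.

The identity \eqref{eqn:Chow} gives a good bound as long as $|p|$ is rarely much smaller than $\|p\|$. On the cube this can fail badly.

\begin{example}\label{example}
Let $p=M(x_1+x_2)x_3+x_4$ with $M$ huge. Then $|p|=1$ on half of the cube, while $\|p\|>M$. However, the small values come from the integer relation $x_1+x_2=0$. We may therefore replace $M$ by $1$ without changing $f$, and then \eqref{eqn:Chow} is effective.
\end{example}

To argue like this in general, we must explain why a polynomial is often small. This is an inverse Littlewood--Offord question, in the sense of Tao and Vu \cite{TV}.

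\section{The approach and the results}

Define the Ackermann functions on the non-negative integers by
$$A_2(t):=2^t,\qquad A_{d+1}(t):=A_d^{(t)}(1).$$
Thus $A_3(t)$ is a tower of $t$ twos. By induction, $A_d(t+1)\ge2A_d(t)$ and $A_d(t)\ge2^t$. Since $\kappa_d$ is monotone, it is enough to consider $\eps=2^{-k}$.

\begin{theorem}[Optimal robust Chow theorem]\label{theorem:main}
For all sufficiently large integers $k$,
$$2^{k^{k/3}}\le1/\kappa_2(2^{-k})\le2^{k^{Ck}}.$$
For each fixed $d\ge3$ and all sufficiently large integers $k$,
$$A_d(\lfloor k/2\rfloor-C)\le1/\kappa_d(2^{-k})\le A_d(Ck).$$
\end{theorem}

So the quasi-polynomial bound is false already for $d=2$. The Ackermann growth in Theorem \ref{theorem:DK} is necessary, and from $d=3$ on each further degree costs exactly one level of the hierarchy. For cubic PTFs, the best error guaranteed by a distance $\delta$ between the parameters is $2^{-\Theta(\log^*(1/\delta))}$, where $\log^*$ is the inverse of $A_3$.

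The upper bounds follow from a general form of Example \ref{example}. Write $t_+=\max(t,0)$.

\begin{theorem}[Soft margin theorem]\label{theorem:margin}
Let $d\ge2$ and let $k$ be sufficiently large. For every PTF $f$ of degree $d$ there is a polynomial $q$ of degree at most $d$ such that $\E(1-fq)_+\le2^{-k}$ and
$$\|q\|\le2^{k^{Ck}}\ \text{ if }d=2,\qquad\|q\|\le A_d(Ck)\ \text{ if }d\ge3.$$
\end{theorem}

\begin{proof}[Proof of the upper bounds in Theorem \ref{theorem:main}]
Suppose that $\E|f-g|\ge2^{-k}$, and take $q$ from Theorem \ref{theorem:margin} with $k+2$ in place of $k$. As $|f-g|\le2$,
$$\|(f-g)^{\le d}\|\,\|q\|\ge\E\,|f-g|fq\ge\E|f-g|-2\E(1-fq)_+\ge2^{-k-1}.$$
The factor $2^{k+1}$ is absorbed by increasing $C$.
\end{proof}

The same computation, together with the lower bounds, shows that Theorem \ref{theorem:margin} is optimal up to the value of $C$. We also obtain an improvement of the bound in \cite{DK} for approximation with integer weights. We do not claim that this one is sharp.

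\begin{corollary}
With $d,k,f$ as above, $f$ agrees, outside a set of measure $2^{-k}$, with the sign of a polynomial of degree at most $d$ with integer coefficients. Its norm is at most $n^{d/2}2^{k^{Ck}}$ if $d=2$, and at most $n^{d/2}A_d(Ck)$ if $d\ge3$.
\end{corollary}

\begin{proof}
Take $q$ with $\E(1-fq)_+\le2^{-k-2}$, so that $\P(fq\le1/2)\le2^{-k-1}$. Round the coefficients of $\lambda q$, where $\lambda=2^k(n+1)^{d/2}$. By Chebyshev's inequality, this changes the value by $\lambda/2$ or more with probability at most $4^{-k}$.
\end{proof}

The plan of replacing $p$ by a better anti-concentrated polynomial was used for $d=1$ in \cite{OS}. Diakonikolas and Kane remarked that they did not know how to extend it even to $d=2$. We carry it out by allowing errors in sign, weighted by their size, and by treating many polynomials at once. Whenever an integer combination of them is often small, an inverse theorem lets us trade one polynomial of top degree for several of lower degree.

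The cost of this trade in degree one is iterated at all higher levels, so it has to be small. Here we use the key idea of Nguyen and Vu \cite{NV}: concentration produces a large level set in frequency space, the dual of this set is small, and the dual contains long sums of the coefficients. For probability $2^{-k}$ this gives a cost of $O(k\log k)$ bits. A cost of $k^2$ would make our bound for $d=2$ exponentially worse, and an exponential cost would lose one Ackermann level in every degree.

The lower bounds are proved in Section \ref{section:lower}, which can be read independently of Sections \ref{section:linear}--\ref{section:margin}.

\section{The inverse theorems}

The theorems in \cite{NV} concern probabilities $n^{-O(1)}$ and allow a set of exceptional coefficients. We need a variant with no relation between $k$ and $n$ and with no exceptions. In return, we can accept a cruder size.

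\begin{theorem}[Inverse theorem for linear forms]\label{theorem:linear}
Let $k\ge2$ be an integer and let $w\in\R^n$ satisfy $\P(|w\cdot x|\le1)\ge2^{-k}$. Then there are $r\le k$ non-zero vectors $z_1,\dots,z_r\in\Z^n$ and reals $g_1,\dots,g_r$ such that
$$\prod_j\|z_j\|_1\le k^{O(k)},\qquad\Big\|w-\sum_jg_jz_j\Big\|\le k^{O(k)}.$$
\end{theorem}

We use it in the following form, which also makes sense in higher degree.

\begin{definition}
Let $P$ have degree at most $d$. A \emph{decomposition} of $P$ is an identity
$$P=\sum_jy_jq_j+e$$
on the cube, together with integers $0\le d_j\le d-1$, such that $\deg q_j\le d_j$, each $y_j$ is a non-zero integer-valued function of degree at most $d-d_j$, and $\deg e\le d$. Its \emph{cost} is $\sum_j\log(3\|y_j\|_\infty)+\log(1+\|e\|)$.
\end{definition}

No bound is imposed on the $q_j$. They play the part of $M$ in Example \ref{example}.

\begin{theorem}[Decomposition theorem]\label{theorem:decomp}
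Let $d\ge1$ and $k\ge2$. If $\deg P\le d$ and $\P(|P|\le1)\ge2^{-k}$, then $P$ has a decomposition of cost at most $\Psi_d(k)$, where
$$\Psi_1(k):=\lceil Ck\log k\rceil,\qquad\Psi_d(k):=2^{Ck}\quad(d\ge2).$$
If $d\ge2$, we may also require that at most $k+2$ indices have $d_j=d-1$, and that $\|y_j\|_\infty\le2^{O(k)}$ for these indices.
\end{theorem}

For $d\ge2$ we start from the next lemma. Statements of this kind are obtained in \cite{DK} from regularity and invariance. Appendix \ref{section:cover} gives a short deduction from \cite{MNV}.

\begin{lemma}\label{lemma:cover}
Under the assumptions of Theorem \ref{theorem:decomp}, there is a set $S$ of at most $2^{O(k)}$ coordinates such that
$$\sum_{|I|=d,\ I\cap S=\emptyset}\widehat P(I)^2\le2^{O(k)}.$$
\end{lemma}

We close this section with some standard facts. By Minkowski's second theorem \cite{Cas}, a lattice $\Lambda$ of rank $r$ contains $r$ independent vectors, the product of whose lengths is at most $r^{r/2}\det\Lambda$. The zero lattice has determinant $1$. If $U\subset\R^s$ is a rational subspace and $D$ is a positive diagonal matrix, then
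\begin{equation}\label{eqn:duality}
\det\big(D(\Z^s\cap U^\perp)\big)=\det D\cdot\det\big(D^{-1}(\Z^s\cap U)\big),
\end{equation}
because the lattice on the left is dual to the projection of $D^{-1}\Z^s$ orthogonal to $D^{-1}U$. Finally, by Bonami's lemma \cite[Chapter 9]{OD} and H\"older's inequality, every $q$ of degree at most $d$ satisfies
\begin{equation}\label{eqn:Bonami}
\E q^4\le9^d\|q\|^4,\qquad\|q\|\le3^d\,\E|q|.
\end{equation}

\section{Proof of Theorem \ref{theorem:linear}}\label{section:linear}

The first three steps follow \cite{NV}; the use of level sets goes back to Hal\'asz \cite{Hal}. The Freiman-type theorem that ends the argument in \cite{NV} has constants too large for us, and the last two steps replace it.

\vskip2mm
{\it A large level set.} Let $\xi$ be a standard Gaussian variable. Since $|\cos t|\le\exp(-\frac12\sin^2t)$,
$$\exp(-\tfrac12)2^{-k}\le\E\exp(-\tfrac12(w\cdot x)^2)=\E\prod_i\cos(w_i\xi)\le\E\exp\Big(-\frac12\sum_i\sin^2(w_i\xi)\Big).$$
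Hence the event $\Omega:=\{\sum_i\sin^2(w_i\xi)\le4k\}$ has
$$\P(\Omega)\ge\exp(-\tfrac12)2^{-k}-\exp(-2k)\ge2^{-k-1}.$$

{\it Double counting.} For $a\in\R$ put $\nu(a):=\E(\sin^2(a\xi)\mid\Omega)^{1/2}$. This function is even and subadditive, and
\begin{equation}\label{eqn:double}
\sum_i\nu(w_i)^2\le4k.
\end{equation}

{\it The dual set.} Let $\Omega^*:=\{a:\nu(a)\le1/2\}$. For $a\in\Omega^*$ we have $\E(\cos2a\xi\mid\Omega)\ge1/2$. If $a_1,\dots,a_J\in\Omega^*$ have mutual distances at least $1$, then by Cauchy--Schwarz
$$\frac{J^2\P(\Omega)}4\le\E\Big|\sum_j\exp(2\sqrt{-1}\,a_j\xi)\Big|^2=\sum_{j,l}\exp(-2(a_j-a_l)^2)\le2J.$$
So $J\le2^{k+4}$, and $\Omega^*$ is covered by $2^{k+4}$ intervals of length $2$.

Let $a\ne0$ and $b=\lceil1/|a|\rceil a$. The numbers $0,b,\dots,2^{k+4}b$ cannot all lie in $\Omega^*$. Hence $\nu(b)\ge2^{-k-5}$ and $\nu(a)\ge2^{-k-6}\min(1,|a|)$. By \eqref{eqn:double},
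\begin{equation}\label{eqn:small}
\sum_i\min(1,w_i^2)\le2^{O(k)}.
\end{equation}

{\it Generators.} We make a greedy choice, as in \cite{AZ,TV}, but in the order given by $\nu$. Arrange that $\nu(w_1)\ge\dots\ge\nu(w_n)$, so that $i\,\nu(w_i)^2\le4k$. For $i=n,n-1,\dots,1$, select $w_i$ if it is at distance more than $1$ from every $\{-1,0,1\}$-combination of the numbers already selected. Let $\gamma_j=w_{i_j}$, $1\le j\le s$, be the selected numbers.

Any two of the $2^s$ sums $\sum_j\pm\gamma_j$ differ by more than $2$. Conditioning on the other signs gives $\P(|w\cdot x|\le1)\le2^{-s}$, so $s\le k$. Approximate each unselected $w_i$ by the nearest combination available at its turn. This yields
$$w=\Gamma\gamma+e_0,$$
where $\Gamma$ is an $n\times s$ matrix with entries in $\{-1,0,1\}$. Its rows $i_1,\dots,i_s$ form an identity matrix, and its $j$-th column is supported on $\{1,\dots,i_j\}$. The $i$-th entry of $e_0$ has absolute value at most $\min(1,|w_i|)$, so $\|e_0\|\le2^{O(k)}$ by \eqref{eqn:small}. If $s=0$ we are done.

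Put $L_j=\sqrt{i_j}$ and $D=\operatorname{diag}(L_1,\dots,L_s)$. Then
\begin{equation}\label{eqn:Gamma}
\|\Gamma\zeta\|\le\sqrt s\,\|D\zeta\|\quad(\zeta\in\R^s),\qquad L_j\nu(\gamma_j)\le2\sqrt k.
\end{equation}
By subadditivity, $\gamma\cdot y\in\Omega^*$ for all $y\in\Z^s$ with $0\le y_j\le L_j/(4k^{3/2})$. There are at least $k^{-O(k)}\det D$ such vectors. For at least a $2^{-k-4}$ fraction of them, $\gamma\cdot y$ lies in one interval of length $2$. Subtracting one of these from the others, we see that
$$Y:=\{y\in\Z^s:\ |y_j|\le L_j\text{ for all }j,\ |\gamma\cdot y|\le2\}$$
has $|Y|\ge k^{-O(k)}\det D$.

\vskip2mm
{\it Rank reduction.} Let $U$ be the span of $Y$, let $t=\dim U$, and let $\Lambda=\Z^s\cap U^\perp$. Choose $u_1,\dots,u_t\in Y$ to maximize the $t$-dimensional volume $V$ spanned by the vectors $D^{-1}u_l$ (with $V=1$ if $t=0$). These vectors have length at most $\sqrt s$, so $V\le k^{k/2}$.

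By maximality, every $y\in Y$ is a combination of the $u_l$ with coefficients in $[-1,1]$. So each coset of $\sum_l\Z u_l$ contains at most $3^t$ points of $Y$, and this lattice has index at least $3^{-t}|Y|$ in $\Z^s\cap U$. By \eqref{eqn:duality},
$$1\le\det(D\Lambda)\le\det D\cdot\frac{3^tV}{|Y|}\le k^{O(k)}V.$$
The first inequality holds because $\Lambda\subset\Z^s$ and all $L_j\ge1$. We conclude both that $\det(D\Lambda)\le k^{O(k)}$ and that $V\ge k^{-O(k)}$.

Let $b$ be the orthogonal projection of $D\gamma$ onto $D^{-1}U$. Then $|b\cdot D^{-1}u_l|=|\gamma\cdot u_l|\le2$. The basis dual to $(D^{-1}u_l)$ consists of vectors of length at most $s^{(t-1)/2}/V$. Hence $\|b\|\le k^{O(k)}$. The vector $\gamma':=\gamma-D^{-1}b$ lies in $U^\perp$, and \eqref{eqn:Gamma} gives $\|w-\Gamma\gamma'\|\le k^{O(k)}$.

By Minkowski's theorem, $U^\perp$ has a basis $\zeta_1,\dots,\zeta_r\in\Lambda$ with $\prod_j\|D\zeta_j\|\le k^{O(k)}$. The vectors $z_j:=\Gamma\zeta_j$ are non-zero and integral, and $\Gamma\gamma'$ lies in their span. Since $\|z_j\|_1\le\|z_j\|^2\le s\|D\zeta_j\|^2$, the proof is complete. \qed

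\section{Proof of Theorem \ref{theorem:decomp}}

If $d=1$, write $P=w\cdot(1,x)$. Then $|P|$ has the same law as $|w\cdot(x_0,x)|$, where $x_0$ is one more random sign. Apply Theorem \ref{theorem:linear}, and take $y_j=z_j\cdot(1,x)$, $q_j=g_j$ and $d_j=0$. From now on let $d\ge2$.

\vskip2mm
{\it Removing degree $d$.} Take $S$ from Lemma \ref{lemma:cover} and write $x=(s,x')$ with $s\in\{-1,1\}^S$. Let $e_0$ be the part of $P$ of degree $d$ in $x'$, so that $\|e_0\|\le2^{O(k)}$. The part of degree exactly $d-1$ in $x'$ has the form
$$Q(s)=Q_0+\sum_{i\in S}s_iQ_i,$$
where the $Q_i$ are polynomials in $x'$. What remains is a sum of $2^{O(k)}$ terms $s^IR_I(x')$ with $I\subset S$, $|I|\le d$ and $\deg R_I\le\min(d-2,d-|I|)$. These terms are admissible in a decomposition, with $d_j=\min(d-2,d-|I|)$. So we only have to decompose $Q(s)$.

\vskip2mm
{\it Good restrictions.} Let $B=1+2^k\|e_0\|$. By Chebyshev's inequality, $\P(|P-e_0|\le B)\ge2^{-k-1}$. Let $Z$ be the set of $\sigma\in\{-1,1\}^S$ for which this event has probability at least $2^{-k-2}$ given $s=\sigma$. Then $Z$ has density at least $2^{-k-2}$.

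For $\sigma\in Z$, apply Lemma \ref{lemma:cover} in degree $d-1$ to the restriction of $(P-e_0)/B$. We get
\begin{equation}\label{eqn:good}
Q(\sigma)=\sum_{i\in S_\sigma}x_iq_{\sigma,i}+e_\sigma,
\end{equation}
where $\deg q_{\sigma,i}\le d-2$, $\deg e_\sigma\le d-1$, and both $|S_\sigma|$ and $\|e_\sigma\|$ are at most $2^{O(k)}$.

\vskip2mm
{\it Interpolation.} Fix $\sigma_0\in Z$ and let $W$ be the span of $Z-\sigma_0$. Choose a maximal $J\subset S$ such that $W$ contains no non-zero $\{-1,0,1\}$-vector supported on $J$. Two points of $Z$ that agree outside $J$ are equal. Hence $|J|\le k+2$, as in Odlyzko's lemma \cite{Odl}.

By maximality, every coordinate vector is congruent modulo $W$ to a $\{-1,0,1\}$-vector supported on $J$. Therefore $s-\sigma_0=y(s)+v(s)$, where $y(s)$ is supported on $J$ and $v(s)\in W$. The entries of $y$ and $v$ are affine functions of $s$ with integer coefficients, bounded by $2|S|+2$ on the cube.

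Choose $\sigma_1,\dots,\sigma_t\in Z$ so that the $\sigma_l-\sigma_0$ form a basis of $W$. Cramer's rule, applied to a non-zero minor, gives $v(s)=\Delta^{-1}\sum_ly_l'(s)(\sigma_l-\sigma_0)$. Here $\Delta$ is a positive integer, and the $y'_l$ are affine, integer-valued and bounded by $t!\,2^t(2|S|+2)\le2^{2^{O(k)}}$. As $Q$ is affine,
$$Q(s)=\sum_{j\in J}y_j(s)Q_j+Q(\sigma_0)+\sum_ly_l'(s)\frac{Q(\sigma_l)-Q(\sigma_0)}\Delta.$$

The first sum supplies the terms with $d_j=d-1$. Substitute \eqref{eqn:good} in the rest. This produces $2^{O(k)}$ terms with $d_j=d-2$, whose integer factors are $x_i$ or $y_l'x_i$. It also produces an error of degree at most $d$ and norm at most $2^{2^{O(k)}}$, which we add to $e_0$. After zero terms are discarded, the total cost is $2^{O(k)}$. \qed

\section{Systems and their models}

For $T>0$ and $t\in\R$ define
$$I_T(t):=\begin{cases}[T,t]&\text{if }t>T,\\ \{t\}&\text{if }|t|\le T,\\ [t,-T]&\text{if }t<-T.\end{cases}$$
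These are the acceptable replacements for $t$: small values must be kept, and large ones may shrink. Let $\ell_T(t,t')$ be the distance from $t'$ to $I_T(t)$, and let $\ell=\ell_1$. The function $\ell_T$ is convex and $1$-Lipschitz in $t'$, and $\ell_T(t,t')=T\ell(t/T,t'/T)$. For $T\ge1$ we have $I_T(t)\subset I_1(t)$.

\begin{definition}
A \emph{system of degree $d$} is a vector $p=(p_1,\dots,p_N)$ of polynomials on a cube, with integer \emph{formal degrees} $0\le d_i\le d$ satisfying $\deg p_i\le d_i$, and positive integer \emph{heights} $H_i$. Its \emph{size} is $\sum_i\log(3H_i)$. The members with $d_i=d$ are the \emph{top} members, and their contribution to the size is the \emph{top size}.

A \emph{test} is a vector $c\in\Z^N$ with $|c_i|\le H_i$ for all $i$. It is a \emph{top test} if $c_i\ne0$ for some top member.

A \emph{model} of $p$ is a vector $p'$ of polynomials with $\deg p_i'\le d_i$. Its \emph{loss} and its \emph{norm} are
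$$\E\max_c\ell(c\cdot p,c\cdot p')\qquad\text{and}\qquad\big\|\max_c|c\cdot p'|\big\|,$$
where $c$ runs over the tests.
\end{definition}

A system of size $K$ has at most $K$ members and at most $2^K$ tests. The maximum is inside the expectation, so the test may depend on $x$. This makes the following substitution possible.

\begin{lemma}[Substitution]\label{lemma:sub}
Let $p$ and $\tilde p$ be systems with $p=Y\tilde p+e$, where $Y$ is a matrix of polynomials and $e$ is a vector of polynomials. Assume that $\deg e_i\le d_i$, and that $\deg Y_{ij}+\tilde d_j\le d_i$ whenever $Y_{ij}\ne0$. Assume also that $Y(x)^{\mathsf T}c$ is a test of $\tilde p$ for every $x$ and every test $c$ of $p$. Let $0<\eta<1$, and put
$$B=1+\big\|\max_c|c\cdot e|\big\|,\qquad T=B^2/\eta.$$
If $\tilde p/T$ has a model of loss at most $\eta/T$ and norm at most $M$, then $p$ has a model of loss at most $2\eta$ and norm at most $TM+B$.
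\end{lemma}

\begin{proof}
We claim that for all real $t,t',b$,
\begin{equation}\label{eqn:shift}
\ell(t+b,t'+b)\le\ell_T(t,t')+(1+|b|)^2/T.
\end{equation}
By the Lipschitz property we may assume that $t'\in I_T(t)$. The case $t'=t$ is trivial, so by symmetry let $T\le t'\le t$. If $t'+b\ge1$, the left side vanishes. Otherwise $T<1+|b|$, and the point $\min(1,t+b)$ of $I_1(t+b)$ is within $1-t'-b\le1+|b|$ of $t'+b$. This proves \eqref{eqn:shift}.

Let $v$ be the given model, and put $p'=TYv+e$. This respects the formal degrees and the norm bound. To bound the loss, apply \eqref{eqn:shift} with $t=(Y^{\mathsf T}c)\cdot\tilde p$, $t'=T(Y^{\mathsf T}c)\cdot v$ and $b=c\cdot e$.
\end{proof}

For integers $m\ge0$ and $\tau,K\ge2$, consider all systems of degree $d$ with at most $m$ top members, top size at most $\tau$ and size at most $K$. Let $F_d(m,\tau,K)$ be the least integer $F\ge K$ such that each of them has a model of loss at most $2^{-K}$ and norm at most $2^F$. Its finiteness will follow by induction. It is non-decreasing in $m,\tau,K$. With $F_d(K):=F_d(K,K,K)$, we have
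$$F_d(m,\tau,K)\le F_d(m,K,K)\le F_d(K),\qquad F_d(0,\tau,K)=F_{d-1}(K)\quad(d\ge1).$$

The base of the induction is a linear programming estimate, related to the classical weight bounds of \cite{MTT,FT}.

\begin{lemma}[Constants]\label{lemma:constants}
$F_0(K)=O(K\log K)$.
\end{lemma}

\begin{proof}
Here $p\in\R^N$, and we may assume that all $p_i\ge0$. The models of loss zero form the polytope of all $u$ with
$$\min(1,c\cdot p)\le c\cdot u\le c\cdot p\quad\text{for all tests $c$ with }c\cdot p\ge0.$$
It contains $p$, and its points have non-negative entries. The norm of such a model is $c^*\cdot u$, where $c^*=(H_1,\dots,H_N)$. Let $u$ minimize this norm.

By Farkas' lemma and Carath\'eodory's theorem, $c^*=\sum_l\alpha_lc^{(l)}$ for some linearly independent tests with $c^{(l)}\cdot p\ge0$, where $\alpha_l>0$ only if the lower constraint for $c^{(l)}$ is tight at $u$. Hence $c^*\cdot u\le\sum_l(\alpha_l)_+$. Complete the $c^{(l)}$ to a basis with coordinate vectors. Its determinant is a non-zero integer, so Cramer's rule gives $|\alpha_l|\le N!\prod_iH_i$. The norm is therefore at most $K\cdot K!\,2^K$.
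\end{proof}

\section{Proof of Theorem \ref{theorem:margin}}\label{section:margin}

{\it Eliminating a top member.} We first treat systems in which some top test is often small.

\begin{lemma}\label{lemma:eliminate}
Let $p$ be a system of degree $d\ge1$ with at most $m$ top members, top size at most $\tau$ and size at most $k$. Suppose that $\P(|c^\circ\cdot p|\le1)\ge2^{-k}$ for some top test $c^\circ$. Then $p$ has a model of loss at most $2^{-k}$ and norm at most $2^{2F}$, where
$$F=F_d\big(m-1,\ \tau+m^2,\ C\tau\Psi_d(k)\big).$$
\end{lemma}

\begin{proof}
By monotonicity we may assume that the top members are exactly $p_1,\dots,p_m$, and that $a:=c^\circ_1\ne0$. Write $\bar c=(c_1,\dots,c_m)$ for the top part of a test.

Let $D=\operatorname{diag}(H_1,\dots,H_m)$ and $\Lambda=\{z\in\Z^m:z\cdot\bar c^\circ=0\}$. By \eqref{eqn:duality}, $\det(D\Lambda)\le\sqrt m\det D$. By Minkowski's theorem there are independent $z_2,\dots,z_m\in\Lambda$ with
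\begin{equation}\label{eqn:top}
\prod_{j=2}^m\|Dz_j\|_1\le m^m\det D.
\end{equation}
Together with $z_1=(1,0,\dots,0)$ they form a basis of $\R^m$. Write $(p_1,\dots,p_m)=\sum_jr_jz_j$, where the $r_j$ are polynomials of degree at most $d$. By Theorem \ref{theorem:decomp},
$$ar_1+\sum_{i>m}c_i^\circ p_i=c^\circ\cdot p=\sum_ly_lq_l+e$$
with cost at most $\Psi:=\Psi_d(k)$. Solving for $r_1$, we find that for every test $c$,
$$c\cdot p=\sum_{j=2}^m(\bar c\cdot z_j)r_j+\sum_{i>m}(ac_i-c_1c_i^\circ)\frac{p_i}a+\sum_lc_1y_l\frac{q_l}a+c_1\frac ea.$$

Form a system $\tilde p$ from the following members:
\begin{itemize}
\item $r_j$ for $2\le j\le m$, with formal degree $d$ and height $\|Dz_j\|_1$;
\item $p_i/a$ for $i>m$, with formal degree $d_i$ and height $2H_1H_i$;
\item $q_l/a$, with the formal degree given by the decomposition and height $H_1\|y_l\|_\infty$.
\end{itemize}
The last identity expresses $p$ through $\tilde p$ as Lemma \ref{lemma:sub} requires, with error vector $(e/a,0,\dots,0)$.

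The new system has $m-1$ top members. By \eqref{eqn:top}, its top size is at most $\tau+m^2$. Its size is at most
$$\tau+m^2+(1+\tau)(k+\Psi)=O(\tau\Psi),$$
since $m\le\tau$ and $m\le k\le\Psi$. With $\eta=2^{-k-1}$, the number $T$ in Lemma \ref{lemma:sub} has $\log T=O(\tau+\Psi)$. So if $C$ is large, $\tilde p/T$ has a model of loss at most $\eta/T$ and norm at most $2^F$, and $T2^F+B\le2^{2F}$.
\end{proof}

{\it Joining two scales.} In general, top tests start to concentrate only at some enormous scale $\lambda$. We combine a model at that scale with a model of the lower members at scale $1$.

\begin{lemma}\label{lemma:recursion}
For $d,m\ge1$,
$$F_d(m,\tau,K)\le4F_d(m-1,\tau+m^2,K'),\quad\text{where }K'=C\tau\Psi_d\big(8F_{d-1}(K+1)\big).$$
\end{lemma}

\begin{proof}
Let $p$ be a system with the given parameters. We may assume that it has a top member. Put
$$L=F_{d-1}(K+1)\ge K+1,\qquad M=2^{5L},\qquad k=8L.$$
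The members that are not top have a model of loss at most $2^{-K-1}$ and norm at most $2^L$. Extend it by zeros to a vector $u$, and let $U=\max_c|c\cdot u|$. Then $\|1+U\|\le2^{L+1}$.

Let $\lambda$ be the least number that is at least $M$ and satisfies $\P(|c\cdot p|\le\lambda)\ge2^{-k}$ for some top test $c$. By Lemma \ref{lemma:eliminate}, $p/\lambda$ has a model $v$ of loss at most $2^{-k}$ and norm at most $2^{2F}$, where $F=F_d(m-1,\tau+m^2,K')\ge k$. Set
$$\theta=M/\lambda,\qquad p'=(1-\theta)u+Mv.$$
The norm of $p'$ is at most $2^L+M2^{2F}\le2^{4F}$. If $\lambda=M$, its loss is at most $M2^{-k}\le2^{-K}$, because $I_M(t)\subset I_1(t)$.

Assume now that $\lambda>M$. Let $\mathcal B$ be the event that $1+U>M$ or that $|c\cdot p|<\lambda$ for some top test. By Chebyshev's inequality and the minimality of $\lambda$,
$$\P(\mathcal B)\le2^{2-8L}+2^{K-k}\le2^{-4L-4}.$$

Fix $x$ and a test $c$. Let $t=c\cdot p$ and $\alpha=c\cdot u$, and let $\beta$ be the point of $I_\lambda(t)$ nearest to $\lambda\,c\cdot v$. Then
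$$\ell(t,c\cdot p')\le M\ell(t/\lambda,c\cdot v)+\ell\big(t,(1-\theta)\alpha+\theta\beta\big).$$
We bound the last term in three cases.
\begin{itemize}
\item If $c$ is not a top test, it is at most $\ell(t,\alpha)$ by convexity, since $\beta\in I_1(t)$.
\item If $c$ is a top test and $x\notin\mathcal B$, it vanishes. Indeed, say $t\ge\lambda$. Then $\lambda\le\beta\le t$ and $|\alpha|\le M-1<t$, so $1\le(1-\theta)\alpha+\theta\beta\le t$.
\item In the remaining case it is at most $1+U$. Indeed, $\theta\beta$ lies between $0$ and $t$, hence within $1$ of $I_1(t)$.
\end{itemize}
By Cauchy--Schwarz, the loss of $p'$ is at most
$$M2^{-k}+2^{-K-1}+2^{L+1}\P(\mathcal B)^{1/2}\le2^{-3L}+2^{-K-1}+2^{-L-1}\le2^{-K}.$$
\end{proof}

{\it Solving the recursion.} For $d=1$, Lemma \ref{lemma:constants} gives $K'=O(\tau K\log^2K)$. Start from $m=k+3$, $\tau=O(k^2)$ and $K=2^{O(k)}$, with $k$ large. During the $m$ steps, $\tau$ stays $O(k^3)$. As long as $K\le2^{k^2}$, each step multiplies $K$ by $O(k^7)$. By induction, $K$ never exceeds $k^{O(k)}$. Using Lemma \ref{lemma:constants} once more at the end, we get
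\begin{equation}\label{eqn:F1}
F_1\big(k+3,O(k^2),2^{O(k)}\big)\le k^{O(k)}.
\end{equation}

For any $d\ge1$, let $\Phi_d(K)=CK\Psi_d(8F_{d-1}(K+1))$. This function is increasing and at least $\max(4K,F_{d-1}(K))$. By Lemma \ref{lemma:recursion},
$$F_d(m,K,K)\le4^mF_{d-1}\big(\Phi_d^{(m)}(K)\big)\le\Phi_d^{(2m+1)}(K).$$
Since $\Phi_1(K)\le K^{O(1)}$, we have $F_1(K)\le2^{2^{O(K)}}\le A_2^{(O(1))}(K)$.

Suppose that $d\ge2$ and $F_{d-1}\le A_d^{(O(1))}$. Then also $\Phi_d\le A_d^{(O(1))}$, and so
\begin{equation}\label{eqn:Fd}
F_d(m,\tau,K)\le A_d^{(O(m))}(K)\qquad(m\ge1).
\end{equation}
As $K\le A_d^{(K)}(1)$, this gives $F_d(K)\le A_{d+1}(O(K))\le A_{d+1}^{(O(1))}(K)$. By induction, \eqref{eqn:Fd} holds for all $d\ge2$.

\vskip2mm
{\it Conclusion.} Let $f=\sgn P$, where $P$ has degree at most $d$ and no zeros on the cube. Scale $P$ so that
$$\P(|P|<1)\le2^{-k-1}\le\P(|P|\le1).$$
Theorem \ref{theorem:decomp} gives $P=\sum_jy_jq_j+e$. The $q_j$, with formal degrees $d_j$ and heights $\|y_j\|_\infty$, form a system of degree $d-1$. It has at most $k+3$ top members, top size $O(k^2)$ and size $2^{O(k)}$. Also $\log(1+\|e\|)\le2^{O(k)}$.

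Regard $P$ as a system with one member of height $1$, and apply Lemma \ref{lemma:sub} with $\eta=2^{-k-2}$. We obtain $q$ of degree at most $d$ with $\E\ell(P,q)\le2^{-k-1}$ and
$$\log\|q\|\le2F_{d-1}\big(k+3,O(k^2),2^{O(k)}\big).$$
Since $(1-fq)_+\le\ell(P,q)+\I_{|P|<1}$, we have $\E(1-fq)_+\le2^{-k}$. If $d=2$, then $\|q\|\le2^{k^{O(k)}}$ by \eqref{eqn:F1}. If $d\ge3$, then by \eqref{eqn:Fd},
$$\|q\|\le A_{d-1}^{(O(k))}\big(2^{O(k)}\big)\le A_{d-1}^{(O(k))}(1)=A_d(O(k)).$$
This proves Theorem \ref{theorem:margin}. \qed

\section{Proof of the lower bounds in Theorem \ref{theorem:main}}\label{section:lower}

We show that one extra degree allows us to compose many examples of degree $d$. Each example cancels the parameters left over by the previous one, and leaves much smaller parameters of its own. The effect resembles the repeated squaring in Khachiyan's example of a semidefinite program with huge solutions (see \cite{PT}).

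\begin{definition}
A \emph{$d$-witness} is a pair $(p,h)$ of functions on a cube such that $\deg p\le d$, $|h|\le1$, $h^{<d}=0$, and $hp>0$ wherever $h\ne0$. We write $t\to_dt'$ if there is a $d$-witness with
$$\E|h|\ge2^{-t},\qquad\|h^{=d}\|\le3^{-d}2^{-t'}.$$
\end{definition}

Given a witness, take $f=\sgn p$ (with $\sgn0=1$) and $g=f-h$. Then $|g|\le1$. Hence $t\to_dt'$ implies $\kappa_d(2^{-t})\le2^{-t'}$. The relation is preserved if we increase $t$ or decrease $t'$.

\begin{lemma}[Telescoping]\label{lemma:telescope}
If $m\ge2$ and $t_0\to_dt_1\to_d\dots\to_dt_m$, then $t_0+2m\to_{d+1}t_m$.
\end{lemma}

\begin{proof}
Let $(p_j,h_j)$ be a witness for $t_{j-1}\to_dt_j$, and place these $m$ witnesses on disjoint sets of variables. Put $\mu_j=\E|h_j|$ and $b_j=h_j^{=d}$. Then $3^d\|b_{j-1}\|\le\mu_j$ for $j\ge2$.

\vskip2mm
{\it Correctors.} Let $j\ge2$. By \eqref{eqn:Bonami}, $|\E\,b_{j-1}q|\le\mu_j\E|q|$ for all $q$ of degree at most $d$. By the Hahn--Banach theorem, there is a function $\psi_j$ of the variables of $h_{j-1}$ with $|\psi_j|\le1$ and $\psi_j^{\le d}=b_{j-1}/\mu_j$. Define
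$$h_j^\pm:=\tfrac12\big(h_j\pm|h_j|\psi_j\big).$$
These functions lie between $0$ and $h_j$. The factors $|h_j|$ and $\psi_j$ depend on disjoint variables, and $\psi_j^{<d}=0$. Therefore
\begin{equation}\label{eqn:pm}
(h_j^\pm)^{\le d}=\tfrac12(b_j\pm b_{j-1}).
\end{equation}

{\it Selectors.} Take $2m$ new signs $\sigma_j,\sigma_j'$ and let $s_j=(\sigma_j+\sigma_j')/2$. For non-zero $v\in\{-1,0,1\}^m$ put
$$\chi_v:=4^{-m}\,\frac{\I_{s=v}-\I_{s=-v}}{2\P(s=v)}.$$
Then $|\chi_v|\le1$, $\E|\chi_v|=4^{-m}$ and $\E\chi_v=0$. By symmetry, $\E\chi_v\sigma_j=\E\chi_v\sigma'_j=\E\chi_vs_j=4^{-m}v_j$. Thus
\begin{equation}\label{eqn:chi}
\chi_v^{\le1}=2\cdot4^{-m}\,v\cdot s.
\end{equation}

{\it The new witness.} Let $v_1,\dots,v_m$ be the coordinate vectors of $\R^m$, and set
$$p:=\sum_{j=1}^mM^js_jp_j,\qquad h:=\chi_{v_1}h_1+\sum_{j=2}^m\big(\chi_{v_j-v_{j-1}}h_j^++\chi_{v_j+v_{j-1}}h_j^-\big).$$
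Clearly $\deg p\le d+1$. The selectors in $h$ have disjoint supports, so $|h|\le1$ and $\E|h|\ge4^{-m}\mu_1\ge2^{-t_0-2m}$.

Consider a point where $h\ne0$, and let $j$ be the largest index with $s_j\ne0$. Then $h_j\ne0$, and $h$ has the sign of $s_jh_j$, which is the sign of $s_jp_j\ne0$. The cube is finite, so if $M$ is large enough we have $hp>0$ at all such points.

By \eqref{eqn:pm} and \eqref{eqn:chi}, $h^{\le d}=0$, and $h^{=d+1}$ is $2\cdot4^{-m}$ times
\begin{align*}
&s_1b_1+\frac12\sum_{j=2}^m\big((s_j-s_{j-1})(b_j+b_{j-1})+(s_j+s_{j-1})(b_j-b_{j-1})\big)\\
&\qquad=s_1b_1+\sum_{j=2}^m(s_jb_j-s_{j-1}b_{j-1})=s_mb_m.
\end{align*}
Hence $\|h^{=d+1}\|\le\|b_m\|/3\le3^{-d-1}2^{-t_m}$.
\end{proof}

{\it Degree one.} As in \cite{DDFS}, we start from threshold gates that need large weights. H\aa stad \cite{Has} (for powers of two) and Alon and Vu \cite{AV} (in general) constructed linear threshold functions of $n$ variables for which every integer representation has a weight of size at least $n^{(1/2-o(1))n}$.

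Take such a function of $n-1$ variables, and absorb the threshold into one more variable. We get a linear form $p$ without zeros on $\{-1,1\}^n$ with the following property. Every $z\in\Z^n$ such that $z\cdot x>0$ on $X:=\{p>0\}$ has $\|z\|_\infty\ge n^{(1/2-o(1))n}$.

Let $b$ be the point of the convex hull of $X$ nearest to the origin. Write $b=\sum_x\pi(x)x$, where $\pi$ is a probability vector supported on $X$. Then $b\ne0$ and $b\cdot x\ge\|b\|^2$ on $X$. Rounding the entries of $nb/\|b\|^2$ gives a vector $z$ as above, so $\|b\|\le n^{-(1/2-o(1))n}$.

With $h(x)=\pi(x)-\pi(-x)$, the pair $(p,h)$ is a $1$-witness. It has $\E|h|=2^{1-n}$ and $\|h^{=1}\|=2^{1-n}\|b\|$. Therefore, for all large integers $n$,
$$n\to_1\lceil\tfrac14n\log n\rceil.$$

{\it Degree two.} Fix a large integer $t_0\ge2^8$ and let $t_{j+1}=\lceil\frac14t_j\log t_j\rceil$. Then $t_j\ge2^{j+8}$, so $t_{j+1}\ge(j+1)t_j/4$ and $t_m\ge m!/4^m$. Lemma \ref{lemma:telescope} with $m=\lfloor(k-t_0)/2\rfloor$ gives $k\to_2k^{k/3}$ for large $k$. This is the required bound.

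\vskip2mm
{\it Higher degrees.} We show by induction on $d\ge2$ that $k\to_dA_d(\lfloor k/2\rfloor-C)$ for large $k$. The case $d=2$ follows from the last paragraph.

Assume the claim for $d$. For large $a$ it gives $3a\to_dA_d(a+2)$, and hence $3a\to_d3A_d(a)$. So if $j_0$ is a large constant, the numbers $t_j=3A_{d+1}(j_0+j)$ satisfy $t_j\to_dt_{j+1}$. By Lemma \ref{lemma:telescope}, $t_0+2m\to_{d+1}A_{d+1}(m)$ for all $m\ge2$. This is the claim for $d+1$, and the proof of Theorem \ref{theorem:main} is complete. \qed

\begin{remark}
The functions $g$ above take fractional values. By adding dummy variables and rounding at random, as in \cite[Section 3.1]{DK}, one can make them Boolean with an arbitrarily small change in both distances. We do not claim that $g$ can also be made a PTF of degree $d$.
\end{remark}

\appendix

\section{Proof of Lemma \ref{lemma:cover}}\label{section:cover}

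We use the following consequence of \cite[Theorem 1.6]{MNV}. Suppose that a multilinear polynomial of degree $d$ has $r$ monomials of degree $d$, on disjoint sets of variables, whose coefficients have absolute value at least $1$. Then it lies in $[-1,1]$ with probability $O(r^{-1/3})$.

Let $\eta=2^{-k}$. Choose $r=2^{O(k)}$ so that $r\ge8/\eta$ and the above probability is at most $\eta/2$. Let $R=8\cdot9^dr$, and write $[a]=\{1,\dots,a\}$.

\vskip2mm
{\it Merging variables.} Let $b:[n]\to[R]\times[d]$ be a uniformly random map, and let $\sigma_i$ and $z_{j,l}$ be independent random signs. The vector with entries $x_i=\sigma_iz_{b(i)}$ is uniform. As a multilinear polynomial in $z$, $P(x)$ has degree at most $d$. The coefficient of $z_{j,1}\cdots z_{j,d}$ is
$$c_j=\sum_{|I|=d,\ b(I)=\{j\}\times[d]}\widehat P(I)\sigma^I.$$
Let $X$ be the number of $j$ with $|c_j|\ge1$. Conditioning on $b$ and $\sigma$ gives $\eta\le\eta/2+\P(X<r)$.

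Given $b$, the $c_j$ are independent. Put $W_j=\E(c_j^2\mid b)$. If $W_j\ge4$, then \eqref{eqn:Bonami} and the Paley--Zygmund inequality give $\P(|c_j|\ge1\mid b)\ge9^{-d}/2$. If this holds for at least $R/2$ indices, then $\E(X\mid b)\ge2r$, and Chebyshev's inequality gives $\P(X<r\mid b)\le2/r\le\eta/4$.

Consequently, with probability at least $\eta/4$, more than half of the $W_j$ are less than $4$. By symmetry, the event $\mathcal D=\{W_1<4\}$ has probability at least $\eta/8$.

\vskip2mm
{\it Density increment.} Let $\rho=(Rd)^{-d}$. Starting from $S=\emptyset$, we fix the values of $b$ on a growing set $S$. Let $\alpha$ be the current conditional probability of $\mathcal D$.

Suppose that some assignment of $b$ on a $d$-set $I$ disjoint from $S$ would bring this probability below $\alpha/2$. Each assignment has probability $\rho$, so another one raises it to at least $\alpha(1+\rho/2)$. Fix that assignment and add $I$ to $S$. The process stops after $O(k/\rho)=2^{O(k)}$ steps.

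Now condition on the fixed values and on $\mathcal D$. By Bayes' rule, every $d$-set $I$ disjoint from $S$ has $b(I)=\{1\}\times[d]$ with conditional probability at least $\rho/2$. Taking the conditional expectation of $W_1$, we obtain
$$\frac\rho2\sum_{|I|=d,\ I\cap S=\emptyset}\widehat P(I)^2\le4,$$
which proves the lemma. \qed

\end{document}
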